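\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title[Self-similar solutions below the affine power]{Closed self-similar solutions to the Gauss curvature flow: \\ the sharp order of the range of uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

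\begin{document}

\begin{abstract}
We prove that the unit $n$-sphere is the only closed strictly convex smooth self-similar solution to the $\alpha$-Gauss curvature flow when $n+2<1/\alpha\le n+2+c\sqrt{n\log n}$, where $c>0$ is a universal constant. No symmetry is assumed. The order $\sqrt{n\log n}$ is optimal: for large $n$, non-spherical solutions exist whenever $1/\alpha\ge n+2+\frac52\sqrt{n\log n}$. The uniqueness proof combines a Bochner type computation with a coupling of two diffusions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha>0$. A family of closed convex hypersurfaces $F:M^n\times[0,T)\to\R^{n+1}$ moves by the $\alpha$-Gauss curvature flow if
\[
\frac{\partial}{\partial t}F=K^\alpha\,\vec n,
\]
where $K$ is the Gauss curvature and $\vec n$ is the inward unit normal. Up to translation and scaling, the hypersurfaces that shrink homothetically under this flow are the solutions of
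\begin{equation}\label{shrinker}
K^\alpha=-\ip{F}{\vec n}. \tag{$*^\alpha$}
\end{equation}
By a \emph{solution} we always mean a closed smooth one that is strictly convex, in the sense that its principal curvatures are positive. In terms of the support function $h$, equation \eqref{shrinker} is the isotropic $L_p$ Minkowski problem $\det(\nabla^2_{S^n}h+hI)=h^{p-1}$ with $p=1-\frac1\alpha$. We ask for which $\alpha$ the unit sphere is the only solution.

\smallskip
The question goes back to W.~Firey \cite{Firey}. B.~Chow \cite{Chow} proved uniqueness for $\alpha=\frac1n$, and B.~Andrews \cite{A99} for $\alpha=1$, $n=2$. In \cite{CD} K.~Choi and P.~Daskalopoulos treated the range $\frac1n<\alpha<1+\frac1n$, and in \cite{BCD}, with S.~Brendle, all $\alpha>\frac1{n+2}$. M.~Ivaki and E.~Milman \cite{IM} later introduced an approach through the local Brunn--Minkowski inequality. At the affine power $\alpha=\frac1{n+2}$ the solutions are ellipsoids, by a theorem of E.~Calabi \cite{Calabi}.

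\smallskip
To describe the smaller powers, we write
\[
\frac1\alpha=n+2+s,\qquad s>0 .
\]
In \cite{A03} B.~Andrews showed that for curves uniqueness holds exactly when $s\le5$. For $n\ge2$ there are non-spherical solutions when $s>n+4$; see \cite{A00,AR,DLL}. The value $s=n+4$ is the first positive one at which solutions bifurcate from the sphere. Y.~Liu and J.~Lu \cite{LL} for $n\ge7$, and S.~Gao and Y.~Wan \cite{GW} for $n\ge11$, found non-spherical solutions with $s$ slightly less than $n+4$.

\smallskip
In the other direction, Y.~Hu and M.~Ivaki \cite{HI} proved uniqueness among unconditional bodies for $s\le1$. Without symmetry, the following was obtained independently by Y.~Wan, by Y.~Liu and J.~Lu, and by D.~Rajpal.

\begin{theoremA}[\cite{Wan}, {\cite[Theorem 1.1]{LL}}, \cite{Raj}]
For each $n\ge2$ there is $\delta_n>0$ such that the unit sphere is the only solution of \eqref{shrinker} when $0<s<\delta_n$.
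\end{theoremA}

The proofs in \cite{LL,Raj} use compactness. The proof in \cite{Wan} is quantitative. It rests on the criterion that a solution is round if the second non-zero eigenvalue of its Hilbert--Brunn--Minkowski operator is at least $1+\frac sn$. A lower bound for this eigenvalue that holds for all convex bodies cannot exceed $1+\frac1n$, as the cube shows \cite{KM}, and so cannot give more than $s\le 1$ through this criterion.

\smallskip
In this paper we show that uniqueness first fails when $s$ is of order $\sqrt{n\log n}$.

\begin{theorem}[Uniqueness]\label{thm:main}
There is a universal constant $c>0$ such that, for every $n\ge2$ and every $\alpha$ with
\[
n+2<\frac1\alpha\le n+2+c\sqrt{n\log n},
\]
the unit sphere is the only closed strictly convex smooth solution of \eqref{shrinker}.
\end{theorem}

Together with \cite{BCD}, this gives uniqueness for every $\alpha\ge(n+2+c\sqrt{n\log n})^{-1}$ other than the affine power. Only the value of the constant can be improved.

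\begin{theorem}[Sharpness]\label{thm:sharp}
There is a universal constant $C$ such that, for every $n\ge2$ and every $\alpha$ with
\[
\frac1\alpha\ge n+2+C\sqrt{n\log n},
\]
equation \eqref{shrinker} has a non-spherical solution with the symmetries of the cube. For all sufficiently large $n$ one can take $C=\frac52$.
\end{theorem}

In high dimensions, then, uniqueness is lost long before the first bifurcation.

\medskip
\textit{Discussion of the proof.} The function $u=\frac12h^2$ on $\R^d$, $d=n+1$, solves a Monge--Amp\`ere equation $\det D^2u=e^{-f}$. We take averages with respect to the probability measure proportional to $e^{-u-f}$, and we choose linear coordinates in which $D^2u$ has average $I$. The goal is to show that $y=\nabla u-x$ vanishes. We measure its size by $J=\E\min(|y|^2,d)$.

In Section \ref{sec:bochner} we differentiate the equation twice and obtain $\E|Dy|^2\le C\frac sdJ$. We also show that, along most lines in any given direction, $y$ is nearly constant over a length of order $\sqrt{\log d}$.

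It remains to bound $J$ by the energy of $y$. The difficulty is that $u+f$ need not be convex, so the measure might consist of distant pieces, with $y$ nearly constant on each. In Section \ref{sec:coupling} we run two Langevin diffusions with independent initial points and the same noise. Their difference soon settles near minus the difference of the initial values of $y$, and then changes slowly. On the other hand, the convexity of $u$ and the estimate along lines pull them together at a speed of order $\sqrt{\log d}$. Comparing the two facts gives $J\le Cs(d\log d)^{-1/2}J$.

Theorem \ref{thm:sharp} is proved in Section \ref{sec:examples} by comparing the ball with its intersection with a small cube.

\begin{remark}[The constants]
We have not optimized $c$, and we do not determine the exact threshold in any dimension $n\ge2$. Our argument treats all $n$ above a universal bound. The finitely many remaining dimensions are covered by Theorem A, on which we do not improve in those dimensions.
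\end{remark}

\section{Preliminaries}\label{sec:pre}

\begin{notation}
We fix a solution of \eqref{shrinker} and use the following conventions.
\begin{enumerate}
\item We put $d=n+1$ and $\lambda=s/d$. We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. In Sections \ref{sec:pre}--\ref{sec:coupling} we assume
\[
d\ge d_0,\qquad 0<s\le\sqrt{d\log d},
\]
where $d_0$ is a sufficiently large universal constant.

\item For a matrix, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ is the operator norm. The nearest point projection onto the ball $\{|x|\le r\}$ is denoted by $\pi_r$.

\item The support function $h>0$ is extended to $\R^d$ with homogeneity one, and
\[
\rho=h(x),\qquad u=\tfrac12\rho^2,\qquad \nu=\frac x{|x|},\qquad f=s\log h(\nu).
\]
We write $H=D^2u$, $H_i=\partial_iH$ and $(u^{ij})=H^{-1}$. The matrix $H$ is positive definite and homogeneous of degree zero.

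\item We let $\mu$ be the probability measure proportional to $e^{-u-f}dx$, with expectation $\E$. Under $\mu$, the variable $\rho$ is independent of all functions homogeneous of degree zero, and $\rho^2$ has the $\chi^2_d$ distribution. In particular $\E\rho^2=d$ and $\E\rho^{-2}=\frac1{d-2}$. The law of $\nu$ has density proportional to $h^{-d-s}$.

\item We set
\[
\cL g=u^{ij}g_{ij}-\ip x{\nabla g},\qquad \Gamma(g)=u^{ij}g_ig_j,\qquad P=u^{ij}H_iH^{-1}H_j\ge0 .
\]
For vector or matrix valued $g$, both $\Gamma(g)$ and $\Var g$ are summed over the components.
\end{enumerate}
\end{notation}

The functions and vector fields to which we apply the next proposition are locally Lipschitz away from the origin. Together with their first derivatives, they grow at most polynomially and are $O(|x|^{-2})$ at the origin. Hence a cut-off near the origin produces no error in the limit.

\begin{proposition}
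We have $\det H=e^{-f}$, and the following hold:
\begin{gather}
\E\dv\Phi=\E\ip{\Phi}{\nabla u+\nabla f},\label{ibp}\\
\Var g\le\E\,\Gamma(g),\label{BL}\\
\E P=\E D^2f,\qquad \E\,\Gamma(H)\le\E\tr(HD^2f),\label{boch}\\
\E x=0,\qquad \E\,\nu\otimes\nu=\tfrac1dI.\label{iso}
\end{gather}
\end{proposition}

\begin{proof}
On the unit sphere, $\det H=h^{n+2}\det(\nabla^2_{S^n}h+hI)=h^{-s}$. Formula \eqref{ibp} is integration by parts.

The Legendre transform $u^*$ satisfies $u^*(\nabla u)=u$. Hence $\nabla u$ pushes $\mu$ forward to the log-concave probability measure proportional to $e^{-u^*}$. For this measure, the Brascamp--Lieb inequality \cite{BL} bounds the variance of a function $G$ by the mean of $\ip{(D^2u^*)^{-1}\nabla G}{\nabla G}$. In the variable $x$ this is \eqref{BL}.

The cofactor matrix of $H$ is divergence free and $u^{ij}u_i=x_j$. Therefore $\E[g\,\cL\tilde g]=-\E[u^{ij}g_i\tilde g_j]$. Differentiating $\log\det H=-f$ twice gives $\cL H=P-D^2f$. We test this against constants and against $H$, and use $\tr(HP)\ge0$, to obtain \eqref{boch}.

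Since $x=\nabla u^*(\nabla u)$, integration by parts against $e^{-u^*}$ gives $\E x=0$ and $\E\,x\otimes\nabla u=I$. By \eqref{ibp} it follows that $\E\,x\otimes\nabla f=0$. As $x\otimes\nabla f=s(\rho^{-2}x\otimes\nabla u-\nu\otimes\nu)$ and $s\neq0$, we get \eqref{iso}.
\end{proof}

The isotropy of $\nu$ is a case of the Chou--Wang obstruction \cite{CW}, and it is also used in \cite{LL,Raj,Wan}. The operator $\cL$, and its use in bounding the fluctuations of a Hessian, come from optimal transport; see \cite{Kol,KK}.

\smallskip
We will use two standard facts about a log-concave random vector $v$; see \cite[Chapter 2]{BGVV}. The first is Borell's inequality $(\E|v|^q)^{1/q}\lesssim\frac qp(\E|v|^p)^{1/p}$ for $1\le p\le q$. The second is that each five-dimensional marginal of $v$ is log-concave, and its density is at most a universal constant times $(\det\operatorname{Cov})^{-1/2}$, where $\operatorname{Cov}$ is the covariance matrix of the marginal.

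\begin{proposition}[Reverse H\"older inequality]\label{prop:RH}
We have $\E h(\nu)^4\lesssim(\E h(\nu)^2)^2$.
\end{proposition}

\begin{proof}
Let $v$ be uniformly distributed in the convex body $\{h\le1\}$, and let $m_k=\E|v|^k$. Then $(d+k)m_k$ is a fixed multiple of $\int_{S^n}h^{-d-k}$. It therefore suffices to show that $m_{s-4}m_s\lesssim m_{s-2}^2$.

Suppose $s\ge5$. The function $\phi(k)=\log m_k$ is convex and $\phi(0)=0$. Hence
\[
\phi'(s-4)\ge\frac{\phi(s-4)}{s-4},\qquad \phi'(s)\le\frac{\phi(2s)-\phi(s)}s .
\]
By Borell's inequality, $\phi(k)/k$ has bounded oscillation on $[s-4,2s]$. Thus $\phi'(s)-\phi'(s-4)\lesssim1$, which gives the claim.

Suppose $s<5$, and rescale $v$ so that $m_2=1$. By Borell's inequality and the monotonicity of $m_k^{1/k}$, it suffices to prove $m_{-4}\lesssim1$. Let $c_1\ge\dots\ge c_d$ be the eigenvalues of the covariance matrix of $v$. Let $\Pi$ be an orthogonal projection of rank six whose range contains $\E v$ and the first five eigenvectors. By \eqref{iso},
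\[
\E\,|v|^{s-2}|\Pi v|^2=6m_s/d\lesssim 1/d .
\]
The Paley--Zygmund inequality gives $\PP(|v|\ge\frac12)\gtrsim1$, and the part of this event where $|\Pi v|^2\ge\frac12|v|^2$ has probability $O(1/d)$. Hence $\sum_{i>5}c_i\ge\E|v-\Pi v|^2\gtrsim1$, and so $S:=\sum_{j\le d/5}c_{5j}\gtrsim1$.

Let $v_j$ be the projection of $v$ onto the span of the eigenvectors numbered $5j-4,\dots,5j$. Its density is $O(c_{5j}^{-5/2})$, so $\E|v_j|^{-4}\lesssim c_{5j}^{-2}$. The convexity of $t\mapsto t^{-2}$ now gives
\[
m_{-4}\le S^{-2}\sum_j\frac{c_{5j}}S\,c_{5j}^2\,\E|v_j|^{-4}\lesssim1.\qedhere
\]
\end{proof}

\section{Bochner type computation}\label{sec:bochner}

Let $A=\E H$. From now until the end of Section \ref{sec:coupling} we use $A^{1/2}x$ as the coordinate, and we call it $x$ again. The functions $\rho,u,f,\nu$ and the measure $\mu$ are carried along. All derivatives, and hence $H$ and $P$, refer to the new coordinate. Thus
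\[
\E H=I .
\]
Since $\det H$ changes only by a constant factor, \eqref{ibp}--\eqref{iso} remain valid.

Let $\theta$ be the constant multiple of $e^{f/s}$ with $\theta>0$ and $\E\theta^2=1$. By Proposition \ref{prop:RH}, $\E\theta^4\lesssim1$. Put $\xi=x/\rho$. There is a positive multiple $Q$ of $A^{-1}$ such that
\[
\theta^{-2}=\ip{Q\xi}\xi,\qquad \nu=\theta Q^{1/2}\xi .
\]
We introduce the following quantities, all homogeneous of degree zero:
\[
X=\frac{\nabla u}\rho,\quad N=\theta^2Q\xi=\theta Q^{1/2}\nu,\quad Y=X-\xi,\quad Z=X-N,\quad R=X\otimes X-N\otimes N .
\]
They satisfy $X=H\xi$ and $\ip X\xi=\ip N\xi=1$. Direct differentiation gives
\begin{equation}\label{df}
\nabla f=s\nabla\log\theta=\frac s\rho Z,\qquad D^2f=\frac s{\rho^2}\big(H-\theta^2Q-2R\big).
\end{equation}
Finally, we set
\[
y=\nabla u-x=\rho Y,\qquad W=|Dy|=|H-I|,\qquad J=\E\min(|y|^2,d),\qquad \sigma^2=\lambda J\le s .
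\]

\begin{theorem}[Bochner type estimate]\label{thm:energy}
We have
\begin{equation}\label{energy}
\E W^2\le\E\,\Gamma(H)\lesssim\sigma^2,\qquad \E|\nabla f|^2\lesssim\lambda\sigma^2,\qquad |\E\ip y{\nabla f}|\lesssim\sigma^2 .
\end{equation}
Moreover, for every unit vector $e$,
\begin{equation}\label{direc}
\E\ip{Pe}e\lesssim\lambda,\qquad \E(\partial_ef)^2\lesssim d^{-1/2}\log d,\qquad \E(\partial_eu)^2\le3 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: directional bounds.} By \eqref{boch} and \eqref{df},
\[
\E P=\frac s{d-2}M,\qquad M:=I-Q-2\E R .
\]
Hence $M\ge0$, and so $Q\le I+2\E\,N\otimes N$. For a unit vector $e$, the Cauchy--Schwarz inequality, $\E\theta^4\lesssim1$ and \eqref{iso} give $\E\ip Ne^2\lesssim\|Q\|d^{-1/2}$. It follows that
\[
\|Q\|\le2,\qquad |N|\le\sqrt2\,\theta,\qquad \|M\|\le5,\qquad \E\ip Ne^2\lesssim d^{-1/2}.
\]
This proves the first bound in \eqref{direc}. Next, \eqref{ibp} and $\E H=I$ give
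\begin{equation}\label{XX}
I=\E\,\nabla u\otimes(\nabla u+\nabla f)=d\,\E\,X\otimes X+s\,\E\,X\otimes Z .
\end{equation}
Since $\ip Xe\ip Ze\ge-\frac14\ip Ne^2$, we obtain $\E\ip Xe^2\le\frac1d+\frac\lambda4\E\ip Ne^2$. Thus $\E|X|^2\le2$ and $\E\ip Ze^2\lesssim d^{-1/2}$, which proves the second bound in \eqref{direc}. The third follows from the second and the first equality in \eqref{XX}.

\smallskip
\emph{Step 2: the trace of $M$.} Put $\varepsilon=(s+1)/d$, which is small, and
\begin{gather*}
\gamma=\E\ip XZ=\E\ip YZ,\qquad a=\tfrac1d\tr Q,\\
\Theta=\E\big[|Z|^2+|R|^2+(\theta^2-1)^2\big],\qquad \Lambda=\E\min(|Y|^2,1)+\E(|X|-2)_+^4 .
\end{gather*}
Applying \eqref{ibp} to $\nabla f$ gives $\tr M=(d-2)\gamma+s\E|Z|^2$. Since $\tr R=2\ip XZ-|Z|^2$, the definition of $M$ then yields
\begin{equation}\label{trQ}
d(1-a)=(d+2)\gamma+(s-2)\E|Z|^2 .
\end{equation}
From $1=\theta\ip{Q^{1/2}\nu}\xi$ we get $|\xi|^{-1}\le\theta|Q^{1/2}\nu|$. Hence $(\E|\xi|^{-1})^2\le a$ by \eqref{iso}. Also $\E|X|^2=1-\lambda\gamma$ by \eqref{XX}. Therefore
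\begin{equation}\label{aup}
1-a\le2-2\E|\xi|^{-1}=\E\Big|X-\frac\xi{|\xi|}\Big|^2+\lambda\gamma .
\end{equation}
The identity $|\xi|^2=1-\ip\xi Y$ shows that $\big||\xi|-1\big|\le|Y|$. So $\big|X-\xi/|\xi|\big|\le\min(2|Y|,|X|+1)$, and the last expectation in \eqref{aup} is $O(\Lambda)$. Now \eqref{trQ} and \eqref{aup} give $\gamma\le C(\Lambda+\varepsilon\Theta)$, while $\tr M\ge0$ gives $\gamma\ge-C\varepsilon\Theta$. Consequently
\begin{equation}\label{trM}
|\gamma|+|1-a|+\tfrac1d\tr M\lesssim\Lambda+\varepsilon\Theta .
\end{equation}

\smallskip
\emph{Step 3: large values of $\theta$.} We claim that
\begin{equation}\label{tail}
\E[\theta^4;\ \theta\ge24]\lesssim\Lambda+\varepsilon\Theta .
\end{equation}
If $a\le\frac12$, this follows from \eqref{trM} and $\E\theta^4\lesssim1$. Suppose $a>\frac12$. We apply \eqref{ibp} to $\psi(\theta)N/\rho$, where $\psi(\theta)=(\theta-12)_+^2$, and find
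\[
\tr Q\;\E[\psi\theta^2]=(d-2)\,\E\big[\psi\ip NX\big]+\E\big[2\psi|N|^2+(s\psi-\theta\psi')\ip NZ\big].
\]
The last expectation is at most $C(s+1)\E[\theta^3(\theta+|X|);\ \theta\ge12]$, which is $O((s+1)(\Theta+\Lambda))$. Using $\psi\theta\le(\psi\theta^2)^{3/4}$ and Young's inequality, we also have
\[
\psi\ip NX\le2\sqrt2\,\psi\theta+\sqrt2\,\psi\theta\,(|X|-2)_+\le\tfrac13\psi\theta^2+C(|X|-2)_+^4 .
\]
As $\tr Q>d/2$, we obtain $\E[\psi\theta^2]\lesssim\Lambda+\varepsilon\Theta$, and \eqref{tail} follows.

\smallskip
\emph{Step 4: the bound $\Theta\lesssim\Lambda$.} Let $\omega=|Y|+|(I-Q)X|$. Then $|Q\xi-X|\le2\omega$. Where $\omega$ is below a small universal constant, $\xi$ and $X$ are bounded and $\theta^{-2}=1+O(\omega)$, so $Z$ and $R$ are $O(\omega)$. Everywhere, the integrand of $\Theta$ is $O(1+\theta^4+|X|^4)$. With \eqref{tail} this gives
\[
\Theta\lesssim\Lambda+\varepsilon\Theta+\E|(I-Q)X|^2 .
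\]
We pair \eqref{XX} with $(I-Q)^2$ and use $\|I-Q\|\le1$ to get
\[
\E|(I-Q)X|^2\lesssim\tfrac1d|I-Q|^2+\lambda\Theta .
\]
Moreover $|I-Q|^2=|M+2\E R|^2\le2\|M\|\tr M+8\Theta$. By \eqref{trM} we conclude that $\Theta\lesssim\Lambda+\varepsilon\Theta$. Hence
\begin{equation}\label{Theta}
\Theta+|\gamma|+\tfrac1d\tr M\lesssim\Lambda .
\end{equation}

\smallskip
\emph{Step 5: the energy of $H$.} By \eqref{boch}, \eqref{df} and $\E H=I$,
\begin{align*}
\E\,\Gamma(H)&\le\frac s{d-2}\Big(\tr M+\E W^2-\E\big[(\theta^2-1)\tr((H-I)Q)\big]-2\E\tr((H-I)R)\Big)\\
&\lesssim\lambda\big(\tr M+\E W^2+d\,\Theta\big).
\end{align*}
Since $\E W^2\le\E\,\Gamma(H)$ by \eqref{BL}, it follows from \eqref{Theta} that $\E\,\Gamma(H)\lesssim s\Lambda$.

It remains to remove the second term of $\Lambda$. We have $\rho\,DX=H-X\otimes X$, and this matrix is nonnegative because $\rho$ is convex. Also $(H-X\otimes X)H^{-1}(H-X\otimes X)=H-X\otimes X$. Hence $|X|^2\le\|H\|$ and $\Gamma(|X|)\le\|H\|/\rho^2$. Where $|X|>2$ we have $\|H\|>4$, and so $\|H\|\le2W$. The function $g=(|X|-2)_+^2$ therefore satisfies $\Gamma(g)\lesssim W^2/\rho^2$. It vanishes on a set of measure at least $\frac12$, because $\E|X|^2\le2$. Thus
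\[
\E g^2\le2\Var g\lesssim\tfrac1d\E W^2\lesssim\lambda\Lambda .
\]
It follows that $\Lambda\lesssim\E\min(|Y|^2,1)\lesssim J/d$, where the last step uses $\mu(\rho^2\ge d/2)\ge\frac12$. In other words, $s\Lambda\lesssim\sigma^2$. Since $\E|\nabla f|^2=\frac{s^2}{d-2}\E|Z|^2$ and $\E\ip y{\nabla f}=s\gamma$, all of \eqref{energy} now follows from \eqref{Theta}.
\end{proof}

Theorem \ref{thm:energy} allows $\E|H-I|^2$ to be as large as $s$. Nevertheless, each single column of $H-I$ is small.

\begin{proposition}\label{prop:column}
For every unit vector $e$ we have $\E|(H-I)e|\lesssim d^{-1/10}$.
\end{proposition}

\begin{proof}
Put $v=(H-I)e$. The definition of $P$ and the Cauchy--Schwarz inequality give
\[
\Gamma(v)\le\|H\|\ip{Pe}e,\qquad \Gamma\big(\ip{He}e^{1/2}\big)\le\tfrac14\ip{Pe}e .
\]
The second inequality, with \eqref{BL}, \eqref{direc} and $\E\ip{He}e=1$, shows that $\E|\ip{He}e-1|\lesssim\sqrt\lambda$ for all unit vectors $e$. By polarization,
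\begin{equation}\label{entry}
\E|\ip v{e'}|\lesssim\sqrt\lambda\qquad\text{for every unit vector }e' .
\end{equation}

Given $r\ge d^{-1/10}$, let $L=(dr^2)^{1/3}\ge1$. Let $\chi$ equal $1$ on $[0,L]$, vanish on $[2L,\infty)$, and be linear in between. For $g=\chi(W)\pi_r(v)$, inequality \eqref{BL} and Theorem \ref{thm:energy} give
\[
\Var g\lesssim L\lambda+r^2s/L^2=2r^2s/L^2 .
\]
Hence the set $U=\{W>L\}\cup\{|g-\E g|>r/4\}$ satisfies
\[
\mu(U)\lesssim s/L^2=s\,d^{-2/3}r^{-4/3}\le d^{-1/30}\sqrt{\log d}.
\]
If $|\E g|>r/2$, then $\ip v{e'}\ge r/4$ outside $U$ for $e'=\E g/|\E g|$, which contradicts \eqref{entry}. So $|\E g|\le r/2$, and $|v|<r$ outside $U$. Integrating in $r$, we obtain
\[
\E|v|\le d^{-1/10}+Cs\,d^{-2/3}d^{1/30}\lesssim d^{-1/10}.\qedhere
\]
\end{proof}

The next proposition is the source of the factor $\sqrt{\log n}$ in Theorem \ref{thm:main}.

\begin{proposition}[Estimate along lines]\label{prop:lines}
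Let $\tau=\frac1{10}\sqrt{\log d}$. For every unit vector $e$, the set
\[
\mathcal G(e)=\big\{x:\ |\nabla u(x+\tau e)-\nabla u(x)-\tau e|\le1\big\}
\]
has $\mu$-measure at least $\frac9{10}$.
\end{proposition}

\begin{proof}
We disintegrate $\mu$ along the lines parallel to $e$, discarding the line through the origin. On each line, parametrized by arc length $t$, let $p(t)$ be the conditional probability density. Put $\phi=\partial_eu$ and $q=|(H-I)e|+|\partial_ef|$. By Proposition \ref{prop:column}, \eqref{direc} and Markov's inequality, the lines with
\[
\int qp\,dt\le d^{-1/12},\qquad \int\phi^2p\,dt\le300
\]
carry at least $0.98$ of the measure. Fix such a line.

The function $\phi$ is increasing and $|\phi'-1|\le q$. On the interval where $|\phi|\le30$ we have $\int p\ge\frac23$, and hence $\int\phi'p\ge\frac12$, while $\int\phi'\le60$. So there is $t_*$ with $|\phi(t_*)|\le30$ and $p(t_*)\ge\frac1{120}$.

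Consider the largest subinterval of $[t_*-2\tau,t_*+2\tau]$ that contains $t_*$ and on which $p\ge d^{-1/24}$. The integral of $q$ over it is at most $1$. Therefore $|\phi(t)-(t-t_*)|\le31$ and $|f(t)-f(t_*)|\le1$ there, and so
\[
p(t)\ge\tfrac1{120}\exp(-2\tau^2-62\tau-1)>d^{-1/24}.
\]
By continuity, the subinterval is all of $[t_*-2\tau,t_*+2\tau]$. In particular, every point with $|t-t_*|\le\tau$ belongs to $\mathcal G(e)$. At the other points $|\phi|\ge\tau-31$ by monotonicity. Their conditional measure is thus at most $300/(\tau-31)^2\le0.01$.
\end{proof}

\section{Synchronous coupling}\label{sec:coupling}

In this section we bound the oscillation of $y$ in terms of $\sigma$, and we prove Theorem \ref{thm:main}. Let $y_*$ be a minimizer of $b\mapsto\E|y-b|$, and put $z=y-y_*$. Given a unit vector $e$, let $\zeta=\ip ez/|z|$, with $\zeta=-1$ where $z=0$. Minimality gives $\E\zeta\le0$. By Markov's inequality for $1+\zeta$,
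\begin{equation}\label{median}
\mu\big(\ip ez\le\tfrac12|z|\big)\ge\tfrac13\qquad\text{for every unit vector }e .
\end{equation}
We also note that, by \eqref{ibp}, \eqref{iso} and \eqref{energy},
\begin{equation}\label{mean}
|\E y|=|\E\nabla f|\lesssim\sigma .
\end{equation}
We start with the small values of $z$.

\begin{proposition}\label{prop:small}
We have $\E\min(|z|^2,1)\lesssim\sigma^2$.
\end{proposition}

\begin{proof}
Let $\chi$ equal $1$ on $[0,\frac14]$, vanish on $[\frac12,\infty)$, and be linear in between. Put $g=\chi(W)\pi_1(z)$. Since $\|H^{-1}\|\le2$ where $W\le\frac12$, we have $\Gamma(g)\lesssim W^2+\Gamma(H)$. Also $|g-\pi_1(z)|\le4W$. Hence $\Var\pi_1(z)\lesssim\sigma^2$, by \eqref{BL} and \eqref{energy}.

Let $b=\E\pi_1(z)$. If $b\ne0$, then \eqref{median} with $e=b/|b|$ shows that $|\pi_1(z)-b|^2\ge\frac34|b|^2$ on a set of measure at least $\frac13$. Thus $|b|^2\le4\Var\pi_1(z)$, and the claim follows.
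\end{proof}

\begin{theorem}[Large values of $z$]\label{thm:large}
With $\ell=d^{1/8}$, we have $\E\big[|z|;\ |z|\ge\ell\big]\lesssim\sigma^2/\tau$.
\end{theorem}

\begin{proof}
\emph{Step 1: the coupling.} Consider the Langevin equation
\[
dx_t=-(\nabla u+\nabla f)(x_t)\,dt+\sqrt2\,dB_t,
\]
where $x_0$ has law $\mu$. The drift is smooth away from the origin, so there is a unique strong solution until the process leaves $\R^d\setminus\{0\}$. This never happens, because the constant function $1$ lies in the closure of $C_c^\infty(\R^d\setminus\{0\})$ in $H^1(\mu)$. The solution is the stationary reversible diffusion with Dirichlet form $\E|\nabla g|^2$; see \cite{FOT}.

Write $y_t=y(x_t)$. The map $y$ is Lipschitz, and the spectral theorem gives
\begin{equation}\label{slow}
\E|y_t-y_0|^2\le2t\,\E W^2\lesssim t\sigma^2 .
\end{equation}
If $\varphi:\R^d\to\R^d$ is $3$-Lipschitz, then reversibility gives
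\begin{equation}\label{rev}
\big|\E\ip{\varphi(y_0)}{y_t-y_0}\big|=\tfrac12\big|\E\ip{\varphi(y_t)-\varphi(y_0)}{y_t-y_0}\big|\lesssim t\sigma^2 .
\end{equation}

Let $x_t'$ be a second stationary solution driven by the same Brownian motion, where $x_0$, $x_0'$ and $B$ are independent. Then $x_0$ is independent of the whole path $x'$, and $x_0'$ is independent of the whole path $x$. Primes will denote evaluation along $x'$. We define
\begin{gather*}
w=y_0-y_0',\qquad \Delta_t=y_t-y_t'-w,\qquad \Psi_t=x_t-x_t'+w,\\
V_t=\nabla u(x_t)-\nabla u(x_t')=\Psi_t+\Delta_t,\qquad \beta_t=\nabla f(x_t)-\nabla f(x_t').
\end{gather*}
The noise cancels in $\Psi$, and $\frac d{dt}\Psi_t=-V_t-\beta_t$. Since $\Psi_0=V_0$,
\begin{equation}\label{duhamel}
\Psi_t=e^{-t}V_0-\int_0^te^{r-t}(\Delta_r+\beta_r)\,dr .
\end{equation}
We will estimate from both sides the quantity
\[
G_t=\ip{x_t-x_t'}{V_t}\ge0,
\]
weighted by $\kappa=\min(|w|^2,1)$. By Proposition \ref{prop:small}, $\E\kappa\lesssim\sigma^2$.

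\smallskip
\emph{Step 2: weighted estimates.} Let $T=\log d$. For $0\le t\le2T$ we claim that
\begin{gather}
|\E\,\kappa\ip w{\Delta_t}|\lesssim T\sigma^2,\qquad |\E\,\kappa\ip w{\beta_t}|\lesssim\sigma^2,\label{w1}\\
|\E\,\kappa\ip w{V_0}|\lesssim\sqrt d\,\sigma^2,\qquad \E\,\kappa|V_0|^2\lesssim d\,\sigma^2 .\label{w2}
\end{gather}
For $b\in\R^d$, put
\[
k(b)=\E\min(|b-y|^2,1),\qquad \varphi(b)=\E\big[\min(|b-y|^2,1)\,(b-y)\big].
\]
Then $\|D\varphi\|\le3k\le3$, $|\nabla k|\le2\sqrt k$ and $\E k(y)=\E\kappa$. The conditional expectation of $\kappa w$ given the path $x$ is $\varphi(y_0)$, and given the path $x'$ it is $-\varphi(y_0')$. So the first bound in \eqref{w1} follows from \eqref{rev}.

Since $(1-\kappa)^2|w|^2\le\kappa$, Jensen's inequality gives $\E|y-\E y-\varphi(y)|^2\le\E\kappa$. With \eqref{energy} and \eqref{mean}, this shows that
\begin{equation}\label{phif}
|\E\ip{\varphi(y)}{\nabla f}|\lesssim\sigma^2 .
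\end{equation}
Now $\E\,\kappa\ip w{\beta_t}=2\E\ip{\varphi(y_0)}{\nabla f(x_t)}$. By \eqref{slow} and \eqref{energy}, replacing $y_0$ by $y_t$ here costs $O(\sqrt{T\lambda}\,\sigma^2)$, and $T\lambda\le1$. So the second bound in \eqref{w1} follows from \eqref{phif}.

Next, \eqref{ibp} gives
\[
\tfrac12\E\,\kappa\ip w{V_0}=\E\ip{\varphi(y)}{\nabla u}=\E\tr\big(D\varphi(y)(H-I)\big)-\E\ip{\varphi(y)}{\nabla f}.
\]
The trace is at most $3\sqrt d\,k(y)W\le3\sqrt d\,(k(y)+W^2)$ in absolute value. This proves the first bound in \eqref{w2}. Finally, we apply \eqref{ibp} to $k(y)\nabla u$. Writing $k$ for $k(y)$, we get
\[
\E\,k|\nabla u|^2\le\E\Big[k(d+\sqrt d\,W)+2W\sqrt k\,|\nabla u|+k|\nabla u||\nabla f|\Big].
\]
Young's inequality and \eqref{energy} yield $\E\,k|\nabla u|^2\lesssim d\sigma^2$. As $\E\,\kappa|V_0|^2\le4\E\,k|\nabla u|^2$, the claim is proved.

\smallskip
\emph{Step 3: the upper bound for $G$.} We have $e^{-T}=1/d$, $\E|\Delta_t|^2\lesssim t\sigma^2$ and $\E|\beta_t|^2\lesssim\lambda\sigma^2$. Hence \eqref{duhamel}, \eqref{w1} and \eqref{w2} give
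\begin{equation}\label{Psi}
\E\,\kappa|\Psi_t|^2+|\E\,\kappa\ip w{\Psi_t}|\lesssim T\sigma^2\qquad\text{for }T\le t\le2T .
\end{equation}
Since $G_t=\ip{w-\Psi_t}{\frac d{dt}\Psi_t+\beta_t}$, we have
\[
\int_T^{2T}G_t\,dt=\Big[\ip w{\Psi_t}-\tfrac12|\Psi_t|^2\Big]_T^{2T}+\int_T^{2T}\ip{w-\Psi_t}{\beta_t}\,dt .
\]
We multiply by $\kappa$ and take expectations. By \eqref{w1}, \eqref{Psi} and $T\lambda\le1$, the result is $O(T\sigma^2)$. We can therefore fix a time $t\in[T,2T]$ with
\begin{equation}\label{Gup}
\E\,\kappa G_t\lesssim\sigma^2 .
\end{equation}

\smallskip
\emph{Step 4: the lower bound for $G$.} For any three points $x,x',x''$, the convexity of $u$ gives
\begin{equation}\label{three}
\begin{split}
\ip{\nabla u(x)-\nabla u(x')}{x-x'}&\ge u(x)-u(x')-\ip{\nabla u(x')}{x-x'}\\
&\ge\ip{\nabla u(x'')-\nabla u(x')}{x-x''} .
\end{split}
\end{equation}
Choose $r_0$ with $\mu(|z|\le r_0)\ge\frac9{10}$ and $\mu(|z|\ge r_0)\ge\frac1{10}$, and let $r=\max(r_0,\ell)$. Write $z_0=z(x_0)$ and $z_0'=z(x_0')$, so that $w=z_0-z_0'$. With $e=z_0/|z_0|$, consider the event
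\[
\mathcal E=\Big\{|z_0|\ge r,\quad |z_0'|\le r_0,\quad \ip e{z_0'}\le\tfrac12|z_0'|,\quad x_t'\in\mathcal G(-e)\Big\}.
\]
Both $x_0'$ and $x_t'$ have law $\mu$ and are independent of $x_0$. By \eqref{median} and Proposition \ref{prop:lines},
\[
\PP(\mathcal E\mid x_0)\ge\tfrac13-\tfrac1{10}-\tfrac1{10}>\tfrac18\qquad\text{whenever }|z_0|\ge r .
\]

On $\mathcal E$ we have $\ip ew\ge\frac12|z_0|$, $|w|\le2|z_0|$ and $\kappa=1$. For $x''=x_t'-\tau e$ we also have $\nabla u(x'')-\nabla u(x_t')=v-\tau e$ with $|v|\le1$. Hence \eqref{three} gives, on $\mathcal E$,
\begin{align*}
G_t&\ge\ip{v-\tau e}{\Psi_t-w+\tau e}\ge\Big(\frac\tau2-2\Big)|z_0|-(\tau+1)|\Psi_t|-\tau^2-\tau\\
&\ge\frac\tau3|z_0|-2\tau|\Psi_t|\ge\frac\tau6|z_0|-\frac{6\tau}\ell|\Psi_t|^2,
\end{align*}
where we used that $|z_0|\ge\ell$ and that $d$ is large. Since $G_t\ge0$ everywhere, \eqref{Psi} and \eqref{Gup} imply
\[
\frac\tau{48}\,\E\big[|z|;\ |z|\ge r\big]\le\E\,\kappa G_t+\frac{6\tau}\ell\,\E\,\kappa|\Psi_t|^2\lesssim\Big(1+\frac{\tau T}\ell\Big)\sigma^2\lesssim\sigma^2 .
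\]
If $r=\ell$, this is the assertion. If $r=r_0$, then $r_0\le10\,\E[|z|;\ |z|\ge r]$, so $\E|z|\le11\,\E[|z|;\ |z|\ge r]$, and the assertion follows again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $d\ge d_0$ and $0<s\le\sqrt{d\log d}$. By Proposition \ref{prop:small} and Theorem \ref{thm:large},
\[
\E\min(|z|^2,d)\le\ell^2\,\E\min(|z|^2,1)+\sqrt d\;\E\big[|z|;\ |z|\ge\ell\big]\lesssim\Big(\ell^2+\frac{\sqrt d}\tau\Big)\sigma^2 .
\]
The same two results and \eqref{mean} give $|y_*|\le|\E y|+\E|z|\lesssim\ell\sigma+\sigma^2/\tau$. Hence $\min(|y_*|^2,d)$ obeys the same bound. Since $y=z+y_*$ and $\ell^2\le\sqrt d/\tau$, we arrive at
\[
J\le C_1\frac s{\sqrt{d\log d}}\,J
\]
with a universal constant $C_1\ge1$. If $s<C_1^{-1}\sqrt{d\log d}$, then $J=0$. In that case $y\equiv0$, so $\det H$ is constant, and hence so is $f$. Thus $h$ is constant on the unit sphere in the original coordinates, and \eqref{shrinker} forces $h\equiv1$ there.

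For the finitely many dimensions $3\le d<d_0$ we use Theorem A. Any $c<C_1^{-1}$ that satisfies $c\sqrt{n\log n}<\delta_n$ in these dimensions has the required property.
\end{proof}

\section{Variational construction}\label{sec:examples}

Producing solutions as extremals within a symmetry class is a known method; compare \cite{A00,DLL}. What gives the sharp order is the choice of competitor. In this section $s>0$ is arbitrary.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $B^d$ be the unit ball. On the convex bodies $\Omega\subset\R^d$ that are invariant under the symmetry group of the cube $[-1,1]^d$, consider the scale invariant functional
\[
\cF(\Omega)=\Big(\frac{|\Omega|}{|B^d|}\Big)^{\frac{d+s}d}\frac1{|S^n|}\int_{S^n}h_\Omega^{-d-s},\qquad \cF(B^d)=1 .
\]
The John ellipsoid of such a body is a centered ball, so after scaling $B^d\subset\Omega\subset\sqrt d\,B^d$. By the Blaschke selection theorem, $\cF$ has a maximizer $\Omega$. Let $h$ be its support function.

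Let $\phi$ be a continuous invariant function on $S^n$, and let $\Omega_t$ be the Wulff shape of $h+t\phi$. Then $h_{\Omega_t}\le h+t\phi$, so the function
\[
t\mapsto|\Omega_t|^{\frac{d+s}d}\int_{S^n}(h+t\phi)^{-d-s}
\]
has a maximum at $t=0$. By Aleksandrov's lemma \cite[Section 7.5]{Sch}, $\frac d{dt}|\Omega_t|=\int\phi\,dS_\Omega$ at $t=0$, where $S_\Omega$ is the surface area measure. Since $S_\Omega$ and $h$ are invariant, $S_\Omega$ has a density that is a positive multiple of $h^{-d-s-1}=h^{-1/\alpha}$. After a dilation the multiple is $1$. This density is positive and Lipschitz. By Caffarelli's regularity theory for the Minkowski problem \cite{Caf1,Caf2}, $h$ is of class $C^{2,\beta}$ with $\nabla^2_{S^n}h+hI>0$, and by Schauder theory it is smooth. So $\partial\Omega$ solves \eqref{shrinker}. It is not a sphere as soon as some competitor has $\cF>1$.

\smallskip
Let $d$ be large. We take
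\[
\Omega'=B^d\cap[-\eta,\eta]^d,\qquad \eta=b\sqrt{\frac{\log d}d},\qquad b=1.001 .
\]
If $g$ is a standard Gaussian vector in $\R^d$, then
\[
\frac{|\Omega'|}{|B^d|}\ge\PP\Big(\max_i|g_i|\le\sqrt{\log d},\ \ |g|\ge\frac{\sqrt d}b\Big)\ge(1-d^{-1/2})^d-e^{-c'd}\ge e^{-2\sqrt d},
\]
where $c'>0$ is universal. We parametrize $S^n$ by $(t,\omega)/\sqrt{1+t^2}$, with $t\in\R$ and $\omega\in S^{n-1}$. The area element is $(1+t^2)^{-d/2}\,dt\,d\omega$, and $h_{\Omega'}(t,\omega)\le1+\eta|t|$. Since $|S^{n-1}|\ge\frac12|S^n|$,
\[
\frac1{|S^n|}\int_{S^n}h_{\Omega'}^{-d-s}\ge\frac12\int_2^{2+1/d}\frac{(1+t^2)^{s/2}}{(1+\eta t)^{d+s}}\,dt\ge\frac{5^{s/2}}{2d}\,e^{-(d+s)(2+1/d)\eta}.
\]
Therefore
\[
\log\cF(\Omega')\ge\Big(\frac{\log5}2-o(1)\Big)s-\big(2b+o(1)\big)\sqrt{d\log d},
\]
where the terms $o(1)$ do not depend on $s$ and tend to zero as $d\to\infty$. Since $\frac54\log5>2.01>2b$, the right side is positive for all large $d$ and all $s\ge\frac52\sqrt{n\log n}$.

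\smallskip
In each of the finitely many remaining dimensions we use the cube $[-1,1]^d$ as the competitor. The minimum of its support function on $S^n$ is $1$. Hence $\cF([-1,1]^d)^{1/(d+s)}$ tends to $2|B^d|^{-1/d}>1$ as $s\to\infty$, and it suffices to enlarge $C$.
\end{proof}

\end{document}
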